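\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{rem}[lemma]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sd}{\mathbin{\triangle}}

\title[Isoperimetry for Fourier concentration operators]{A sharp isoperimetric theorem for Fourier concentration operators on two arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Concentration operator, plunge region, isoperimetric inequality, projection body, entanglement entropy}
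\subjclass[2020]{47B35, 47A75, 42B10, 52A40}

\begin{document}

\begin{abstract}
We ask how close a Fourier concentration operator can be to an orthogonal projection when its spatial and frequency domains are arbitrary measurable subsets of $\R^d$, and only the product $R^d$ of their measures is prescribed.

For the usual measures of deviation, including the entanglement entropy, we show that the infimum is of order $R^{d-1}\log R$ and identify its leading coefficient as $R\to\infty$. Almost optimal domains converge, up to affine maps and subsequences, to a convex body and its projection body. Intervals are asymptotically optimal on the line, as are disks and squares in the plane. In higher dimensions, the asymptotic optimality of balls is equivalent to Petty's conjectured projection inequality. We also prove a converse to the known plunge region estimates: a deviation of order $R^{d-1}\log R$ forces both domains to be close to sets of bounded perimeter.

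The proofs combine the stability of the Brunn--Minkowski inequality, a Gaussian monotonicity formula, and a wave-packet expansion at each scale.
\end{abstract}

\maketitle

\section{Introduction and results}

Two measurable sets $E,F\subseteq\R^d$, $d\ge1$, determine the \emph{Fourier concentration operator}
\begin{equation}\label{eq:S}
S=S_{E,F}=\chi_F\F^{-1}\chi_E\F\chi_F,\qquad \F f(\xi)=\int_{\R^d}f(x)e^{-2\pi i x\cdot\xi}\,dx .
\end{equation}
When both sets have finite positive measure, $S$ has eigenvalues $\lambda_n\in[0,1]$ that add up to $R^d$, where
\[R=(|E||F|)^{1/d}.\]
Applications treat $S$ as a projection of rank $R^d$. The error comes from the eigenvalues in the \emph{plunge region} $M_\varepsilon(S)=\{n:\varepsilon<\lambda_n<1-\varepsilon\}$, and is measured by traces $\tr g(S)=\sum_n g(\lambda_n)$. We call a continuous function $g$ on $[0,1]$ \emph{admissible} if
\[c\,\lambda(1-\lambda)\le g(\lambda)\le C\big(\lambda(1-\lambda)\big)^\alpha\]
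for some $c,C,\alpha>0$. Admissible traces include $\tr(S-S^2)$, the von Neumann and R\'enyi entropies, and the averaged count $\varepsilon^{-1}\int_0^\varepsilon\#M_t(S)\,dt$.

For dilations of two fixed bounded smooth domains $A,B$ and admissible $g$,
\begin{equation}\label{eq:widom}
\tr g(S_{RB,A})=\Big(\frac{\U(g)}{4\pi^2}\,W(A,B)+o(1)\Big)R^{d-1}\log R,\qquad R\to\infty,
\end{equation}
where, with $\nu$ denoting the unit normal,
\[
\U(g)=\int_0^1\frac{g(\lambda)\,d\lambda}{\lambda(1-\lambda)},\qquad
W(A,B)=\int_{\partial A}\int_{\partial B}|\nu_A\cdot\nu_B| .
\]
For polynomials, this is due to Landau and Widom \cite{LW} when $d=1$, and to Sobolev \cite{So1} when $d\ge2$. It extends to admissible $g$ by approximation \cite{LSS}, because $\tr (S-S^2)^\alpha=O(R^{d-1}\log R)$ for every $\alpha>0$ \cite{So2,KRD}. Non-asymptotic upper bounds for $\#M_\varepsilon(S)$ on two non-convex domains were obtained by Marceca, Romero and Speckbacher \cite{MRS}, and improved in \cite{HIM,KL,Az}.

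All these results start from domains with some boundary regularity. They leave open whether other domains do better. A competitor may depend on $R$, have arbitrarily many components, and carry arithmetic structure at many scales. Such structure does matter. The two cut-offs in \eqref{eq:S} commute if $E$ and $F$ are $\Z^d$-periodic, and in a finite abelian group a subgroup and its annihilator produce an exact projection.

In this article we solve this optimization problem to leading order, in every dimension and with both sets arbitrary.

\subsection{The isoperimetric inequality}
The \emph{projection body} $\Pi K$ of a set $K$ of finite perimeter is the convex body with support function $e\mapsto\frac12\int_{\partial K}|e\cdot\nu_K|$. Put
\[
p_d=\min\{|\Pi K|:\ K\subseteq\R^d\text{ a convex body},\ |K|=1\},\qquad \gamma_d=\frac{d\,p_d^{1/d}}{2\pi^2}.
\]
Our main result is the following.

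\begin{theorem}\label{th1}
For every $d\ge1$ and every admissible $g$,
\begin{equation}\label{eq:main}
\lim_{R\to\infty}\ \inf_{|E||F|=R^d}\ \frac{\tr g(S_{E,F})}{R^{d-1}\log R}=\gamma_d\,\U(g),
\end{equation}
where the infimum runs over all pairs of measurable subsets of $\R^d$.
\end{theorem}

On the line $p_1=2$. In the plane $\Pi K$ is a rotated copy of $K-K$, so $p_2=4$, and the minimum is attained by every centrally symmetric convex body. Hence
\[\gamma_1=1/\pi^2,\qquad \gamma_2=2/\pi^2 .\]
For $d\ge3$, Petty \cite{Pe} conjectured that $p_d$ is attained by ellipsoids; see \cite[Section 10.9]{Sch}. A ball $K$ of unit volume has $W(K,K)=2d|\Pi K|^{1/d}$. By \eqref{eq:widom} and \eqref{eq:main}, Petty's conjectured inequality is therefore equivalent to the asymptotic optimality of a pair of balls. Nothing below depends on that conjecture.

\subsection{Optimal domains}
A \emph{normalization} of $(E,F)$ is a pair
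\[A=TF,\qquad B=R^{-1}T^{-\top}E,\]
where $T$ is linear and $\det T=1/|F|$. Then $|A|=|B|=1$, and $S_{RB,A}$ is unitarily equivalent to $S_{E,F}$. For a sequence of pairs $(E_k,F_k)$ we write $S_k,R_k,A_k,B_k$. Convergence of measurable sets means that the measure of the symmetric difference tends to zero.

\begin{theorem}\label{th2}
Suppose that $R_k\to\infty$ and that $\tr g(S_k)\sim\gamma_d\,\U(g)R_k^{d-1}\log R_k$ for one admissible $g$. Then, along a subsequence and for suitable normalizations and translations,
\[B_k\to K,\qquad A_k\to p_d^{-1/d}\,\Pi K,\]
where $K$ is a centrally symmetric convex body with $|K|=1$ and $|\Pi K|=p_d$.
\end{theorem}

Thus both limits are intervals when $d=1$. When $d=2$, they are a symmetric convex body and its rotation by a right angle.

\subsection{Non-asymptotic estimates and boundary regularity}
The next theorem gives a lower bound for every $R$. It also shows that boundary regularity, which is an assumption in \cite{MRS,HIM,KL,Az}, is necessary in a weak form for a deviation of the optimal order.

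\begin{theorem}\label{th3}
There are $c_d,C_d>0$ such that the following holds for all $E,F\subseteq\R^d$ of finite positive measure.
\begin{enumerate}
\item[(i)] $\tr(S-S^2)\ge c_d\,R^{d-1}\log(1+R)$.
\item[(ii)] Let $M\ge1$ and $0<\beta\le1/2$. Assume that $R\ge R_0(d,M,\beta)$ and
\begin{equation}\label{eq:H}
\tr(S-S^2)\le M R^{d-1}\log R .
\end{equation}
Then there are a normalization $(A,B)$, independent of $\beta$, and finite unions $D,\widetilde D$ of grid cubes of side $\rho=R^{-1+\beta}$ such that
\[
\Per(D)+\Per(\widetilde D)+\frac{|A\sd D|+|B\sd\widetilde D|}{\rho}\le\frac{C_dM^d}{\beta}.
\]
\end{enumerate}
\end{theorem}

Note that $\tr(S-S^2)=\int_0^{1/2}(1-2t)\,\#M_t(S)\,dt$. By part (i), an estimate $\#M_\varepsilon(S)\le C\log(1/\varepsilon)^q$ that is valid for all $\varepsilon\in(0,1/2)$ requires $C\ge c_{d,q}R^{d-1}\log(1+R)$, whatever the domains are.

\subsection{Counting eigenvalues}
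The plunge region at a single threshold can be empty for a trivial reason. If $E$ is the unit cube and $F\subseteq\Z^d+[0,\theta]^d$, the sampling theorem gives $\|S\|\le\theta^d$. Such operators are far from projections. Under \eqref{eq:H}, every spectral window is populated.

\begin{theorem}\label{th4}
Suppose that $R_k\to\infty$ and that \eqref{eq:H} holds with a fixed $M$. Then, for $0<a<b<1$,
\[
\liminf_{k\to\infty}\frac{\#\{n:\ \lambda_n(S_k)\in(a,b)\}}{R_k^{d-1}\log R_k}\ \ge\ \gamma_d\log\frac{b(1-a)}{a(1-b)} .
\]
\end{theorem}

The method also applies when one of the domains is prescribed.

\begin{rem}\label{rem}
Fix an admissible $g$ and a set $E$ of finite positive measure and finite perimeter. Then, as $|F|\to\infty$,
\[
\tr g(S_{E,F})\ge\Big(\frac{\U(g)}{2\pi^2}\,|\Pi E|^{1/d}-o(1)\Big)|F|^{1-1/d}\log|F| .
\]
If equality holds asymptotically along a sequence $F_k$, then translates of $|F_k|^{-1/d}F_k$ converge to $|\Pi E|^{-1/d}\,\Pi E$.
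\end{rem}

\subsection{Significance}
Concentration operators supply orthonormal families with small spectral leakage, such as the tapers used in spectral estimation. Let $f_1,\dots,f_N\in L^2(F)$ be orthonormal, with $N\ge R^d$, and let $g(\lambda)=\min\{\lambda,1-\lambda\}$. Then
\[\sum_j\langle Sf_j,f_j\rangle\le \tfrac N2+\sum_n(\lambda_n-\tfrac12)_+=\tfrac12\big(N+R^d-\tr g(S)\big).\]
Theorem \ref{th1} therefore yields an uncertainty principle that no choice of domains can avoid:
\[
\sum_{j=1}^N\int_{\R^d\smallsetminus E}|\F f_j|^2\ \ge\ \big(\gamma_d\log2-o(1)\big)R^{d-1}\log R .
\]

For $g(\lambda)=-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)$, the trace $\tr g(S)$ is the entanglement entropy of the region $F$ in the free Fermi gas with Fermi sea $E$ \cite{GK,LSS}, and $\U(g)=\pi^2/3$. So the logarithmically enhanced area law is a lower bound for all Fermi seas and all regions. The least possible entropy is asymptotic to $\frac13\log R$ on the line and to $\frac23R\log R$ in the plane. For a given smooth Fermi sea, the asymptotically least entangled region has the shape of its projection body.

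\subsection{Methods and related literature}
The proof has three steps. First, we consider the sets of translations that almost preserve $F$. If $S$ is close to a projection, these sets almost attain equality in the Brunn--Minkowski inequality. A theorem of Figalli and Jerison \cite{FJ1} makes them almost convex, which selects the normalization and leads to Theorem \ref{th3}. Second, a monotonicity formula shows that both domains look like half-spaces at most scales and near most boundary points. Third, we expand the trace in wave packets, scale by scale. All terms are non-negative, so irregular scales and locations can be discarded, and only strong operator convergence is needed on the rest.

Several ingredients have precedents. Christ \cite{Ch} applied inverse sumset theorems to level sets of convolutions. The link between perimeter and logarithmically divergent Fourier integrals appears in \cite{FJ2}. The monotonicity formula rests on the reverse Gaussian isoperimetric inequality of Bakry and Ledoux \cite{BL}, and the selection of flat scales is in the spirit of Cheeger, Kleiner and Naor \cite{CKN}. The half-line model is classical \cite{KP,LW}, as is the iteration of $\Pi$ in Lemma \ref{lem:geo} \cite[Section 10.9]{Sch}.

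For polynomials, \eqref{eq:widom} has been extended to dilations of fixed sets of finite perimeter by Dam Larsen, Fournais, Seiringer and Solovej; see the account in \cite{KL}. That formula does not address sets that vary with $R$. The closest result on optimal domains is the theorem of Abreu and Speckbacher \cite{AS}, who proved the Donoho--Stark conjecture: if $d=1$ and $E$ is an interval, then intervals maximize the largest eigenvalue among sets $F$ of given measure. See also \cite{NRT,Ze}. Their inequality is exact for every $R$. Our sharp constants are asymptotic, concern fixed spectral thresholds, and give no information on the largest eigenvalue. On the other hand, they hold in all dimensions with both domains free.

Section \ref{sec:pre} collects notation and the results that we quote. Theorem \ref{th3} is proved in Section \ref{sec:ap}. Section \ref{sec:flat} treats flatness, and Section \ref{sec:half} the half-space model. Theorems \ref{th1}, \ref{th2} and \ref{th4} are proved in Section \ref{sec:main}, and Remark \ref{rem} in Section \ref{sec:rem}.

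\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
Constants implied by $\lesssim$ depend only on $d$. The closed ball with center $x$ and radius $r$ is $\mathbb B(x,r)$. We write $G_r$ for the centered Gaussian density with covariance $r^2\,\mathrm{Id}$, and $G=G_1$. We use Moyal's formula in the following form: if $T\ge0$ is an operator on $L^2(\R^d)$ and $\psi_{x,\zeta}(y)=e^{2\pi i\zeta\cdot(y-x)}\psi(y-x)$, then
\begin{equation}\label{eq:moyal}
\iint\langle T\psi_{x,\zeta},\psi_{x,\zeta}\rangle\,dx\,d\zeta=\|\psi\|_2^2\,\tr T .
\end{equation}

\subsection{Sumsets and perimeters}
For a compact set $K\subseteq\R^d$ of positive measure, the Brunn--Minkowski inequality gives $|K+K|\ge2^d|K|$. By \cite[Theorems 1.1 and 1.2]{FJ1}, there is $\sigma_d>0$ such that
\begin{equation}\label{eq:FJ}
|K+K|\le(1+\sigma_d)2^d|K|\quad\Longrightarrow\quad|\conv K|\le2|K| .
\end{equation}

Let $Z$ be an origin-symmetric convex body with support function $h_Z$. For $f\in BV(\R^d)$ put $P_Z(f)=\int h_Z(\nabla f)$, where $\nabla f$ is understood as a measure. Sets are identified with their indicator functions. For $f\ge0$, the coarea formula reads $P_Z(f)=\int_0^\infty P_Z(\{f>s\})\,ds$. The Wulff inequality states that
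\begin{equation}\label{eq:wulff}
P_Z(A)\ge d\,|Z|^{1/d}|A|^{1-1/d},\qquad 0<|A|<\infty,
\end{equation}
with equality for dilates of $Z$. It is stable \cite[Theorem 1.1]{FMP}: if $|A_k|\to1$ and $P_Z(A_k)\to d|Z|^{1/d}$, then translates of $A_k$ converge to $|Z|^{-1/d}Z$. (For $d=1$ this is trivial.)

For $0\ne f\in BV(\R^d)$, let $\Pi f$ be the convex body with support function $e\mapsto\frac12\int|e\cdot\nabla f|$. For each $e$, this quantity is lower semicontinuous under $L^1$ convergence of $f$. We extend $W$ by
\begin{equation}\label{eq:W}
W(f,\tilde f)=\iint|\nabla f(x)\cdot\nabla\tilde f(\xi)|=2P_{\Pi\tilde f}(f)=2P_{\Pi f}(\tilde f).
\end{equation}
By the triangle inequality, $W$ does not increase when either argument is convolved with a probability density.

\section{Almost periods}\label{sec:ap}

Let $(A,B)$ be a normalization of $(E,F)$, and define
\[
\omega_A(t)=|A\smallsetminus(A+t)|,\qquad K_A(\delta)=\{t:\omega_A(t)\le\delta\},\qquad d\mu_A=|\F\chi_A(t)|^2\,dt .
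\]
We use the same notation for $B$. The function $\omega_A$ is even, subadditive and positive off the origin. Moreover, $1-\omega_A=\chi_A*\chi_{-A}$ is continuous, vanishes at infinity, and has integral $1$. Hence, for $0<\delta<1$, the set $K_A(\delta)$ is a compact symmetric neighborhood of $0$, and
\begin{equation}\label{eq:K}
K_A(\delta)+K_A(\delta)\subseteq K_A(2\delta),\qquad |K_A(1/2)|\le2 .
\end{equation}
The measure $\mu_A$ is a probability measure with density at most $1$.

The number $\tr(S-S^2)$ is the squared Hilbert--Schmidt norm of $(1-\chi_A)\F^{-1}\chi_{RB}\F\chi_A$. Also, $S_{RB,A}$ and $S_{RA,B}$ have the same non-zero eigenvalues. Therefore
\begin{equation}\label{eq:Lambda}
\Lambda:=\frac{\tr(S-S^2)}{R^{d-1}}=R\int\omega_A(t/R)\,d\mu_B(t)=R\int\omega_B(t/R)\,d\mu_A(t).
\end{equation}
In particular, the next two lemmas remain true with $A$ and $B$ exchanged.

\subsection{A scale with small doubling}

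\begin{lemma}\label{lem:conv}
We have $\Lambda\ge\min\{R/8,1/32\}$. In addition, there is $C_0=C_0(d)$ such that, if $\Lambda_0:=(2+\Lambda)^{C_0}\le R$, then
\[|\conv K_A(\delta)|\le2^{d+2}\delta^d\qquad\text{for some }\delta\in[1/\Lambda_0,1/4].\]
\end{lemma}

\begin{proof}
Let $v_j=2^{jd}|K_A(2^{-j})|$. By \eqref{eq:K} and the Brunn--Minkowski inequality,
\[2^{d+1}\ge v_1\ge v_2\ge\cdots.\]
Put $\eta=\Lambda/R>0$. By \eqref{eq:Lambda} and Markov's inequality, $\mu_B(R\,K_A(2\eta))\ge1/2$, so $|K_A(2\eta)|\ge R^{-d}/2$. Suppose that $\eta\le1/8$, and choose $m\ge2$ with $2\eta\le2^{-m}<4\eta$. Then $v_m\ge\frac12(4\Lambda)^{-d}$, and
\begin{equation}\label{eq:ratio}
1\le v_1/v_m\le4(8\Lambda)^d .
\end{equation}
This proves the first claim.

Let $\ell\ge2$ be the least integer with $(1+\sigma_d)^{\ell-1}>4(8\Lambda)^d$. For a suitable $C_0$ we have $(1+8\Lambda)2^\ell\le\Lambda_0$. If $\Lambda_0\le R$, it follows that $\eta\le1/8$ and $\ell\le m$. By \eqref{eq:ratio}, $v_{j-1}\le(1+\sigma_d)v_j$ for some $2\le j\le\ell$. Set $\delta=2^{-j}$. By \eqref{eq:K}, the set $K_A(\delta)$ satisfies the hypothesis of \eqref{eq:FJ}, and so $|\conv K_A(\delta)|\le2v_j\delta^d\le2^{d+2}\delta^d$.
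\end{proof}

\subsection{The logarithm}

\begin{lemma}\label{lem:log}
Suppose that $K_A(\delta)\subseteq\mathbb B(0,L\delta)$ for some $\delta\ge1/\Lambda_0$ and $L\ge1$. Let $\tau=R/\Lambda_0$. Then
\begin{equation}\label{eq:log}
\omega_B(\xi)\lesssim\frac{L\,\Lambda\,|\xi|}{1+\log(\tau|\xi|)},\qquad|\xi|\ge1/\tau .
\end{equation}
\end{lemma}

\begin{proof}
If $|t|>L\delta$, then $\omega_A(t)>\delta$. If $0<|t|\le L\delta$, choose an integer $n$ with $L\delta<n|t|\le2L\delta$. Then $\omega_A(t)\ge\omega_A(nt)/n\ge|t|/(2L)$. In both cases $2L\,\omega_A(t)\ge\min\{|t|,\delta\}$, and \eqref{eq:Lambda} gives
\[\int\min\{|t|,\tau\}\,d\mu_B(t)\le2L\Lambda .\]
On the other hand, Plancherel's theorem shows that $\omega_B(\xi)=\int(1-\cos2\pi t\cdot\xi)\,d\mu_B(t)$. For every integer $j\ge0$, subadditivity then implies
\[\omega_B(\xi)\le2^j\omega_B(2^{-j}\xi)\lesssim\int\min\{2^j,2^{-j}|t|^2|\xi|^2\}\,d\mu_B(t).\]
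We sum over all $j\ge0$ with $2^j\le\tau|\xi|$. The sum of the integrands is $\lesssim|\xi|\min\{|t|,\tau\}$, and \eqref{eq:log} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
{\bf Step 1}. Assume that $\Lambda_0\le\sqrt R$, and take $\delta$ from Lemma \ref{lem:conv}. A linear map of determinant one acts on $K_A(\delta)$ as it acts on $A$. By John's theorem, we can thus choose the normalization so that $K_A(\delta)\subseteq\mathbb B(0,L\delta)$ with $1\le L\lesssim1$. Then \eqref{eq:log} holds. Since $|K_B(1/2)|\le2$, there is $\xi$ with $1\le|\xi|\lesssim1$ and $\omega_B(\xi)>1/2$. For this $\xi$, \eqref{eq:log} gives $\Lambda\gtrsim1+\log R$.

If instead $\Lambda_0>\sqrt R$, then $2+\Lambda>R^{1/(2C_0)}$. Together with $\Lambda\ge\min\{R/8,1/32\}$, this gives $\Lambda\gtrsim\log(1+R)$. Part (i) is proved.

\smallskip\noindent{\bf Step 2}. Assume \eqref{eq:H}. For large $R$ we have $\Lambda_0\le R^{\beta/2}\le R^{1/4}$. In the normalization of Step 1, \eqref{eq:log} yields
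\begin{equation}\label{eq:omB}
\omega_B(\xi)\lesssim\beta^{-1}M|\xi|,\qquad|\xi|\ge\rho=R^{-1+\beta}.
\end{equation}
It also yields $\omega_B(\xi)\le C_1M|\xi|$ for $|\xi|\ge R^{-1/2}$, with $C_1=C_1(d)$.

Apply Lemma \ref{lem:conv} to $B$, obtaining $\delta'\ge1/\Lambda_0$ with $|\conv K_B(\delta')|\lesssim\delta'^d$. For large $R$ we have $\delta'/(C_1M)\ge R^{-1/2}$, so $K_B(\delta')$ contains the centered sphere of radius $\delta'/(C_1M)$. Considering the convex hull of this sphere and a point $\xi\in K_B(\delta')$, we find that $|\xi|(\delta'/M)^{d-1}\lesssim\delta'^d$. Thus Lemma \ref{lem:log} applies with $A$ and $B$ exchanged and $L\lesssim M^{d-1}$. It gives
\begin{equation}\label{eq:omA}
\omega_A(t)\lesssim\beta^{-1}M^d|t|,\qquad|t|\ge\rho .
\end{equation}

\smallskip\noindent{\bf Step 3}. Let $N=M^d/\beta$. Every $t$ with $|t|\le\sqrt d\rho$ is a difference of two vectors with lengths in $[\rho,3\sqrt d\rho]$. By \eqref{eq:omA}, it satisfies $\omega_A(t)\lesssim N\rho$. Let $D$ be the union of the grid cubes $Q$ of side $\rho$ with $|Q\cap A|>|Q|/2$. There are finitely many of them, and, summing over all grid cubes,
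\[
|A\sd D|\le\frac2{\rho^{d}}\sum_Q|Q\cap A|\,|Q\smallsetminus A|\le\frac2{\rho^{d}}\int_{|t|\le\sqrt d\rho}\omega_A(t)\,dt\lesssim N\rho .
\]
Furthermore,
\[\rho\Per(D)=\sum_{i=1}^d|D\sd(D+\rho e_i)|\le2\sum_{i=1}^d\big(|A\sd D|+\omega_A(\rho e_i)\big)\lesssim N\rho .\]
The set $\widetilde D$ is obtained from \eqref{eq:omB} in the same way.
\end{proof}

\section{Flatness at most scales}\label{sec:flat}

\subsection{A monotonicity formula}
Let $\Phi$ be the standard normal distribution function, and let $I=\Phi'\circ\Phi^{-1}$, with $I(0)=I(1)=0$. Then $I'=-\Phi^{-1}$ and $I''=-1/I$. We also have
\[u(1-u)\lesssim I(u)\lesssim\sqrt{u(1-u)},\]
and $I(u)/(u(1-u))\to\infty$ as $u\to0$ or $u\to1$.

Let $\X=\{\phi\in L^\infty(\R^d):0\le\phi\le1\}$, with the weak$^*$ topology. This space is compact and metrizable. If a sequence in $\X$ converges to an indicator function, then it converges in $L^1_{\rm loc}$. On $\X$ we consider the continuous functionals
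\[a(\phi)=\int\phi\,G,\qquad b(\phi)=\int y\,\phi(y)G(y)\,dy .\]
For the half-space $H_{n,v}=\{y:y\cdot n>-v\}$, with $|n|=1$, we have $a=\Phi(v)$ and $b=\Phi'(v)n$. If $a(\phi)=\Phi(v)$, then
\[I(a(\phi))-n\cdot b(\phi)=\int(y\cdot n+v)(\chi_{H_{n,v}}-\phi)\,G\,dy,\]
and the integrand is non-negative. Consequently,
\begin{equation}\label{eq:bath}
|b(\phi)|\le I(a(\phi)),
\end{equation}
and, for $0<a(\phi)<1$, equality holds only if $\phi$ is the indicator of a half-space.

Let $D$ be a non-empty finite union of grid cubes of side $\rho$, and put $u_r=\chi_D*G_r$. The values of $a$ and $b$ at the blow-up $(D-x)/r$ are $u_r(x)$ and $r\nabla u_r(x)$. Define
\[
J(r)=\frac1r\int I(u_r),\qquad d\pi_r=\frac{I(u_r)\,dx}{rJ(r)},\qquad V_r=\frac{r\nabla u_r}{I(u_r)},\qquad e(r)=\int(1-|V_r|^2)\,d\pi_r .
\]
Here $J(r)$ is a perimeter at scale $r$, and $\pi_r$ is a probability measure that samples points near the boundary. By \eqref{eq:bath}, $|V_r|\le1$. The \emph{excess} $e(r)\ge0$ measures the failure of flatness.

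\begin{lemma}\label{lem:mono}
For every $r>0$,
\begin{gather}
-rJ'(r)/J(r)=e(r),\label{eq:mono}\\
\|\nabla u_r\|_1\le J(r)\lesssim\Per(D),\label{eq:J}\\
\int|V_r|^2\,\frac{I(u_r)}{u_r(1-u_r)}\,d\pi_r\lesssim1 .\label{eq:tight}
\end{gather}
\end{lemma}

\begin{proof}
Write $u=u_r$. This function and its derivatives have Gaussian decay, and $\Phi^{-1}(u)$ is Lipschitz because $|V_r|\le1$. This justifies the integrations by parts below. Since $\partial_ru=r\Delta u$,
\[
(rJ)'=r\int I'(u)\Delta u=r\int\frac{|\nabla u|^2}{I(u)}=J\int|V_r|^2\,d\pi_r,
\]
which is \eqref{eq:mono}.

The first inequality in \eqref{eq:J} follows from $|V_r|\le1$. For the second, we may assume that $r\le\rho$, because $J$ is non-increasing. Gaussian tail bounds give $I(u(x))\lesssim e^{-\dist(x,\partial D)/r}$. The boundary $\partial D$ consists of $\rho^{1-d}\Per(D)$ faces of cubes, and each face contributes $\lesssim r\rho^{d-1}$ to the integral of this majorant.

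For \eqref{eq:tight}, let $\phi$ be the indicator of $(D-x)/r$. By the Cauchy--Schwarz inequality,
\[r^2|\nabla u|^2=|b(\phi)|^2\le a(\phi)\int|y|^2\phi\,G\,dy=u\,(r^2\Delta u+d\,u).\]
We multiply by $(1-u)/u$ and integrate to get
\[
\int\frac{1-u}{u}\,r^2|\nabla u|^2\le\int r^2|\nabla u|^2+d\int u(1-u)\lesssim\int I(u).
\]
The same argument for $1-\phi$ gives this bound with the weight $u/(1-u)$. Adding the two bounds and dividing by $rJ(r)$ proves \eqref{eq:tight}.
\end{proof}

\subsection{Blow-up limits}
At a scale with small excess, a random blow-up is close to a half-space whose offset is Gaussian and independent of its normal.

\begin{lemma}\label{lem:blow}
Consider a sequence of sets $D$ as above, measurable sets $A$, and scales $r$, along which
\[e(r)\to0,\qquad\frac{|A\sd D|}{rJ(r)}\to0 .\]
Let $x$ be a random point with law $\pi_r$. Then, along a subsequence,
\[
\big(\chi_{(A-x)/r},\ V_r(x),\ I(u_r(x))\big)\longrightarrow\big(\chi_{H_{n,v}},\ n,\ \Phi'(v)\big)
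\]
in distribution, where $(n,v)$ has law $d\sigma(n)\,\Phi'(v)\,dv$ for some probability measure $\sigma$ on the unit sphere.
\end{lemma}

\begin{proof}
Let $\phi_x=\chi_{(D-x)/r}$. By compactness, we may assume that $\phi_x$ converges in distribution to a random element $\phi$ of $\X$. Since $e(r)\to0$, we have $|V_r(x)|\to1$ in probability, so $|b(\phi)|=I(a(\phi))$ almost surely. By \eqref{eq:tight}, it also follows that
\[
\limsup\,\pi_r\{u_r\notin[\theta,1-\theta]\}\lesssim\sup_{0<u<\theta}\frac{u(1-u)}{I(u)},\qquad 0<\theta<1/2 .
\]
The right-hand side tends to $0$ with $\theta$. Thus $0<a(\phi)<1$ almost surely, and $\phi=\chi_{H_{n,v}}$ for a random pair $(n,v)$.

Let $\sigma$ be the law of $n$, and let $\mathfrak m$ be the law of $(n,v)$ multiplied by $1/\Phi'(v)$. For every $\Psi\in C(\X)$ with compact support in $\{0<a<1\}$,
\[
\frac1{rJ(r)}\int\Psi(\phi_x)\,dx=\EE\,\frac{\Psi(\phi_x)}{I(a(\phi_x))}\longrightarrow\int\Psi(\chi_{H_{n,v}})\,d\mathfrak m .
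\]
Translations of $\R^d$ act on $\X$ by homeomorphisms that preserve $\{0<a<1\}$. Composing $\Psi$ with one of them does not change the left-hand side. Hence $\mathfrak m$ is invariant under $(n,v)\mapsto(n,v+n\cdot y)$ for every $y\in\R^d$.

Now disintegrate $\mathfrak m$ with respect to $\sigma$, and let $y$ range over $\mathbb Q^d$. For almost every $n$, the fiber measure is a Radon measure on $\R$ that is invariant under a dense set of translations. It is therefore a multiple of $dv$. The multiple is $1$, since $\Phi'$ has integral $1$ against both measures. This identifies the law of $(n,v)$.

The quantities $V_r(x)$ and $I(u_r(x))$ are functions of $\phi_x$ that are continuous on $\{0<a<1\}$, so they converge jointly with $\phi_x$. Finally, the density of $\pi_r$ is at most $1/(rJ(r))$, so
\[\EE\int|\chi_{(A-x)/r}-\phi_x|\,G\le\frac{|A\sd D|}{rJ(r)}\to0 .\]
We may thus replace $\phi_x$ by $\chi_{(A-x)/r}$.
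\end{proof}

\section{Half-space vs.\ half-space}\label{sec:half}

To avoid counting the same part of a trace twice, we assign a range of scales to each point. For a measurable set $A$, let
\[
m_r^A(x)=\sup_{0<s\le r}\frac{|\mathbb B(x,s)\smallsetminus A|}{|\mathbb B(x,s)|},\qquad
X_r(A)=\{x:\ m_r^A(x)\le\tfrac14<m_{2r}^A(x)\}.
\]
Since $m_r^A$ is non-decreasing in $r$,
\begin{equation}\label{eq:overlap}
\int_0^\infty\chi_{X_r(A)}(x)\,\frac{dr}r\le\log2,\qquad x\in\R^d .
\end{equation}
For a half-space $H=H_{n,v}$, the set $\{m_r^H=1/4\}$ is a hyperplane, and
\[X_1(H)=\{y:\kappa\le y\cdot n+v<2\kappa\}\]
for a constant $\kappa=\kappa(d)>0$.

Fix a non-negative $g\in C_c(0,1)$ and a unit vector $\psi\in L^2(\R^d)$. For measurable sets $A,B$, possibly of infinite measure, define
\[
\Theta(A,B)=\big\langle g(S_{B,A})\chi_{X_1(A)}\psi,\ \chi_{X_1(A)}\psi\big\rangle\ge0 .
\]

\begin{lemma}\label{lem:half}
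(i) If $\chi_{A_k}\to\chi_H$ and $\chi_{B_k}\to\chi_{\widetilde H}$ in $\X$, where $H,\widetilde H$ are half-spaces, then $\Theta(A_k,B_k)\to\Theta(H,\widetilde H)$.

(ii) If $n,\tilde n$ are unit vectors and $n\cdot\tilde n\ne0$, then
\[
\iint_{\R^2}\Theta(H_{n,v},H_{\tilde n,w})\,dv\,dw=\frac{\log2}{4\pi^2}\,\U(g)\,|n\cdot\tilde n| .
\]
\end{lemma}

\begin{proof}
(i) The indicators converge in $L^1_{\rm loc}$, and hence strongly as multiplication operators. It follows that $S_{B_k,A_k}\to S_{\widetilde H,H}$ strongly. By polynomial approximation, the same holds after applying $g$. The weak type bound for the Hardy--Littlewood maximal function shows that $m_r^{A_k}\to m_r^H$ locally in measure for $r=1,2$. Since $\{m_r^H=1/4\}$ is a null set, $\chi_{X_1(A_k)}\psi\to\chi_{X_1(H)}\psi$ in $L^2$.

(ii) We start with the one-dimensional operators $S_\pm=S_{\R_\pm,\R_+}$. On $L^2(\R_+)$ they have the kernels $\frac12\delta(s-s')\pm\frac i{2\pi}\,{\rm p.v.}\frac1{s-s'}$. The unitary map $f\mapsto e^{t/2}f(e^t)$ turns $S_\pm$ into convolution on $\R$ with
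\[\frac12\delta(t)\pm\frac i{4\pi}\,{\rm p.v.}\frac1{\sinh(t/2)} .\]
This is the Fourier multiplier with symbol $\lambda_\pm(z)=\frac12(1\pm\tanh 2\pi^2z)$, which satisfies $|\lambda_\pm'|=4\pi^2\lambda_\pm(1-\lambda_\pm)$. The interval $[\kappa,2\kappa)$ becomes an interval of length $\log2$. Therefore $T_\pm=\chi_{[\kappa,2\kappa)}\,g(S_\pm)\,\chi_{[\kappa,2\kappa)}$ has trace
\[\tr T_\pm=\log2\int_\R g(\lambda_\pm(z))\,dz=\frac{\log2}{4\pi^2}\,\U(g).\]

In $\R^d$ we use the coordinates $y=y'+s\,\tilde n/(n\cdot\tilde n)$, where $y'\perp n$ and $s=y\cdot n$. The spatial cut-off is $\{s>-v\}$. Since $\tilde n\cdot\nabla=(n\cdot\tilde n)\partial_s$, the frequency cut-off acts only in $s$. It is given by $\{(n\cdot\tilde n)\zeta>-w\}$, where $\zeta$ is dual to $s$. On each line $y'=\text{const}$, the operator that defines $\Theta$ is thus $T_\pm$, with the sign of $n\cdot\tilde n$, conjugated by the time-frequency shift with parameters $(v,\,w/(n\cdot\tilde n))$. We apply \eqref{eq:moyal} on each line and integrate over $y'$. The result is $|n\cdot\tilde n|\,\|\psi\|_2^2\tr T_\pm$.
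\end{proof}

\section{Eigenvalue estimates for two domains}\label{sec:main}

Throughout this section, $(E_k,F_k)$ is a sequence with $R_k\to\infty$ that satisfies \eqref{eq:H} with a fixed $M$. We let $(A_k,B_k)$ be the normalizations from Theorem \ref{th3}, and set
\[f_k=\chi_{A_k}*G_{1/\log R_k},\qquad\tilde f_k=\chi_{B_k}*G_{1/\log R_k}.\]
The index $k$ is dropped when no confusion can arise.

Fix $\beta$, let $D$ be the union of cubes from Theorem \ref{th3}, and put $r_0=1/\log R$. Then $\|f-u_{r_0}\|_{W^{1,1}}\lesssim|A\sd D|/r_0$. Also, $\|u_{r_0}-\chi_D\|_1\lesssim r_0\Per(D)$ and $\|\nabla u_{r_0}\|_1\le\Per(D)$. Hence
\begin{equation}\label{eq:f}
\|f-u_{r_0}\|_{W^{1,1}}\to0,\qquad\|f-\chi_A\|_1\to0,\qquad\|\nabla f\|_1=O(1).
\end{equation}
The same is true on the frequency side. Objects built from $\widetilde D$ carry a tilde.

\subsection{The geometric inequality}

\begin{lemma}\label{lem:geo}
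(i) $P_Z(f_k)\ge(d-o(1))|Z|^{1/d}$, uniformly over origin-symmetric convex bodies $Z$.

(ii) $|\Pi f_k|\ge p_d-o(1)$.

(iii) Suppose that $Z_k\to Z$ are origin-symmetric convex bodies and $P_{Z_k}(f_k)\to d|Z|^{1/d}$. Then translates of $A_k$ converge to $|Z|^{-1/d}Z$.

The same statements hold for $\tilde f_k$ and $B_k$. In particular,
\begin{equation}\label{eq:Wlow}
W(f_k,\tilde f_k)\ge(2d-o(1))\max\{|\Pi f_k|,|\Pi\tilde f_k|\}^{1/d}\ge2d\,p_d^{1/d}-o(1).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:f}, $|\{f_k>s\}\sd A_k|\to0$, locally uniformly in $s\in(0,1)$. Part (i) then follows from the coarea formula and \eqref{eq:wulff}.

For (ii), take $Z=\Pi f_k$. By \eqref{eq:W}, part (i) and the definition of $p_d$,
\[
d|Z|=P_Z(Z)=P_{\Pi Z}(f_k)\ge(d-o(1))|\Pi Z|^{1/d}\ge(d-o(1))\,p_d^{1/d}|Z|^{1-1/d}.
\]

In (iii) we also have $P_Z(f_k)\to d|Z|^{1/d}$, since $\|\nabla f_k\|_1$ is bounded. So the deficit of $\{f_k>s\}$ in \eqref{eq:wulff}, integrated over $s$, tends to zero. We can thus choose $s_k\in(1/3,2/3)$ with $P_Z(\{f_k>s_k\})\to d|Z|^{1/d}$, and apply the stability of \eqref{eq:wulff} to these sets.

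Finally, \eqref{eq:Wlow} follows from \eqref{eq:W}, (i) and (ii).
\end{proof}

\subsection{Summing over scales}

\begin{proposition}\label{prop}
For every lower semicontinuous $g:[0,1]\to[0,\infty)$ with $g(0)=0$,
\begin{equation}\label{eq:liminf}
\liminf_{k\to\infty}\frac{\tr g(S_k)}{R_k^{d-1}\log R_k}\ge\frac{\U(g)}{4\pi^2}\,\liminf_{k\to\infty}W(f_k,\tilde f_k)\ge\gamma_d\,\U(g).
\end{equation}
\end{proposition}

\begin{proof}
The second inequality is \eqref{eq:Wlow}. For the first, monotone approximation allows us to assume that $g\in C_c(0,1)$. We take $S=S_{RB,A}$, and fix $0<\beta<1/4$ together with the corresponding sets $D,\widetilde D$.

\smallskip\noindent{\bf Step 1}. We select the good scales. Each spatial scale $r$ is paired with the frequency scale $\tilde r=1/(Rr)$. By Lemma \ref{lem:geo}(i), with $Z$ a ball, and by \eqref{eq:f}, we have $\|\nabla u_{r_0}\|_1\gtrsim1$ for large $k$. Lemma \ref{lem:mono} then shows that, on $(0,r_0]$, the function $J$ lies between two positive constants independent of $k$. The same holds for $\tilde J$. Integrating \eqref{eq:mono} gives
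\[\int_0^{r_0}\big(e(r)+\tilde e(r)\big)\frac{dr}r=O(1).\]
The map $r\mapsto\tilde r$ preserves $dr/r$ and the interval $[R^{-1+2\beta},R^{-2\beta}]$, which lies in $(0,r_0]$ for large $k$. Therefore the set
\[
\mathcal G_k=\big\{r\in[R^{-1+2\beta},R^{-2\beta}]:\ e(r)+\tilde e(\tilde r)\le(\log R)^{-1/2}\big\}
\]
satisfies
\begin{equation}\label{eq:good}
\int_{\mathcal G_k}\frac{dr}r=(1-4\beta-o(1))\log R .
\end{equation}

\smallskip\noindent{\bf Step 2}. Let $t(r)=\tr\big(\chi_{X_r(A)}\,g(S)\,\chi_{X_r(A)}\big)$. We claim that, uniformly for $r\in\mathcal G_k$,
\begin{equation}\label{eq:claim}
R^{1-d}\,t(r)\ge\frac{\log2}{4\pi^2}\,\U(g)\,W(u_r,\tilde u_{\tilde r})-o(1).
\end{equation}
It suffices to show that every sequence $r=r_k\in\mathcal G_k$, defined for infinitely many $k$, has a subsequence along which \eqref{eq:claim} holds.

Consider the unitary operators
\[U_{x,\xi}\psi(y)=r^{-d/2}e^{2\pi iR\xi\cdot(y-x)}\psi\big((y-x)/r\big).\]
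The map $T\mapsto U_{x,\xi}^*TU_{x,\xi}$ replaces the spatial domain $A$ by $(A-x)/r$, the set $X_r(A)$ by $X_1((A-x)/r)$, and the frequency domain $RB$ by $(B-\xi)/\tilde r$. By \eqref{eq:moyal},
\[t(r)=R^d\iint\Theta\Big(\frac{A-x}r,\frac{B-\xi}{\tilde r}\Big)\,dx\,d\xi .\]
Let $x$ and $\xi$ be independent random points with laws $\pi_r$ and $\tilde\pi_{\tilde r}$. Since $r\tilde r=1/R$,
\begin{align*}
R^{1-d}\,t(r)&=J(r)\tilde J(\tilde r)\;\EE\,\frac{\Theta\big((A-x)/r,(B-\xi)/\tilde r\big)}{I(u_r(x))\,I(\tilde u_{\tilde r}(\xi))},\\
W(u_r,\tilde u_{\tilde r})&=J(r)\tilde J(\tilde r)\;\EE\,|V_r(x)\cdot\widetilde V_{\tilde r}(\xi)| .
\end{align*}
Both $|A\sd D|/r$ and $|B\sd\widetilde D|/\tilde r$ are $O(R^{-\beta})$. So Lemma \ref{lem:blow} applies on both sides, and provides a subsequence and measures $\sigma,\tilde\sigma$. The second expectation converges to
\[c=\iint|n\cdot\tilde n|\,d\sigma(n)\,d\tilde\sigma(\tilde n).\]
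By Lemma \ref{lem:half}(i) and the continuous mapping theorem, the non-negative variable in the first expectation converges in distribution to $\Theta(H_{n,v},H_{\tilde n,w})/(\Phi'(v)\Phi'(w))$. By Fatou's lemma and Lemma \ref{lem:half}(ii), the lower limit of that expectation is at least
\[
\iint\!\!\iint\Theta(H_{n,v},H_{\tilde n,w})\,dv\,dw\,d\sigma(n)\,d\tilde\sigma(\tilde n)\ge\frac{\log2}{4\pi^2}\,\U(g)\,c .
\]
As $J(r)\tilde J(\tilde r)$ is bounded, \eqref{eq:claim} follows.

\smallskip\noindent{\bf Step 3}. For $r\in\mathcal G_k$ we have $r,\tilde r\le r_0$. The semigroup property of Gaussians and \eqref{eq:f} give
\[W(u_r,\tilde u_{\tilde r})\ge W(u_{r_0},\tilde u_{r_0})=W(f,\tilde f)+o(1).\]
If $\varphi_n$ are the normalized eigenfunctions of $S$, then $t(r)=\int_{X_r(A)}\sum_ng(\lambda_n)|\varphi_n|^2$. Combining \eqref{eq:overlap}, \eqref{eq:good} and \eqref{eq:claim}, we obtain
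\[
\tr g(S)\ge\frac1{\log2}\int_{\mathcal G_k}t(r)\,\frac{dr}r\ge\Big((1-4\beta)\frac{\U(g)}{4\pi^2}\,W(f,\tilde f)-o(1)\Big)R^{d-1}\log R .
\]
The functions $f,\tilde f$ do not depend on $\beta$. We let $k\to\infty$ and then $\beta\to0$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{th4}]
Apply Proposition \ref{prop} to $g=\chi_{(a,b)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
For the lower bound, it is enough to consider sequences with $\tr g(S_k)=O(R_k^{d-1}\log R_k)$. Since $g(\lambda)\ge c\lambda(1-\lambda)$, such sequences satisfy \eqref{eq:H}, and Proposition \ref{prop} applies.

For the upper bound, let $K$ attain $p_d$, and let $K^*=p_d^{-1/d}\Pi K$. Then $|K^*|=|K|=1$ and
\[W(K^*,K)=2P_{\Pi K}(K^*)=2d\,p_d^{1/d}=4\pi^2\gamma_d .\]
By \eqref{eq:W} and the weak continuity of surface area measures \cite[Section 4.2]{Sch}, $W$ is continuous on pairs of convex bodies. We approximate $K^*$ and $K$ by smooth convex bodies of unit volume and apply \eqref{eq:widom}.
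\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Again \eqref{eq:H} holds. Proposition \ref{prop}, applied to all subsequences, shows that $W(f_k,\tilde f_k)\to2d\,p_d^{1/d}$. By \eqref{eq:f}, the bodies $\Pi\tilde f_k$ and $\Pi f_k$ are uniformly bounded. By \eqref{eq:Wlow} and Lemma \ref{lem:geo}(ii), their volumes tend to $p_d$. Blaschke's selection theorem gives a subsequence with $\Pi\tilde f_k\to Z$ and $\Pi f_k\to\widetilde Z$, where $Z,\widetilde Z$ are origin-symmetric convex bodies of volume $p_d$.

By \eqref{eq:W} and Lemma \ref{lem:geo}(iii), translates of $A_k$ converge to $p_d^{-1/d}Z$, and translates of $B_k$ converge to $K:=p_d^{-1/d}\widetilde Z$. The corresponding translates of $\tilde f_k$ converge to $\chi_K$ in $L^1$, so $\Pi K\subseteq Z$ by lower semicontinuity. Since $|\Pi K|\ge p_d=|Z|$, we conclude that $\Pi K=Z$.
\end{proof}

\section{Proof of Remark \ref{rem}}\label{sec:rem}

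By scaling, we may assume that $|E|=1$, so that $|F|=R^d$. As before, it suffices to consider a sequence $F_k$ that satisfies \eqref{eq:H}, and to argue along subsequences. The normalizations of Section \ref{sec:main} have the form
\[A_k=T_k(F_k/R_k),\qquad B_k=T_k^{-\top}E,\qquad\det T_k=1 .\]
By \eqref{eq:omB}, $\omega_E(T_k^\top\xi)=\omega_{B_k}(\xi)\le1/2$ on a centered sphere that does not depend on $k$. The set $K_E(1/2)$ is bounded, and hence so are the maps $T_k$. We may thus assume that $T_k\to T$ and that $\Pi\tilde f_k\to Z$.

Then $\tilde f_k\to\chi_{T^{-\top}E}$ in $L^1$, and lower semicontinuity gives $Z\supseteq\Pi(T^{-\top}E)=T\,\Pi E$. By \eqref{eq:liminf} and \eqref{eq:Wlow},
\[
\liminf_{k\to\infty}\frac{\tr g(S_k)}{R_k^{d-1}\log R_k}\ge\frac{d\,\U(g)}{2\pi^2}\,|Z|^{1/d}\ge\frac{d\,\U(g)}{2\pi^2}\,|\Pi E|^{1/d}.
\]
This is the claimed inequality, because $d\log R_k=\log|F_k|$. In the case of asymptotic equality, $Z=T\,\Pi E$ and $W(f_k,\tilde f_k)\to2d|Z|^{1/d}$. By Lemma \ref{lem:geo}(iii), translates of $A_k$ converge to $|Z|^{-1/d}Z$. Applying $T_k^{-1}$, we find that translates of $F_k/R_k$ converge to $|\Pi E|^{-1/d}\,\Pi E$. \qed

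\begin{thebibliography}{99}
\bibitem{AS} L.~D. Abreu and M.~Speckbacher. Optimal concentration in the Paley--Wiener space. arXiv:2607.19192, 2026.
\bibitem{Az} A.~Azimifard. Plunge bounds for Fourier concentration operators: geometry, smoothing, and wave packets. arXiv:2610.09406, 2026.
\bibitem{BL} D.~Bakry and M.~Ledoux. L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. \emph{Invent. Math.} 123, 1996.
\bibitem{CKN} J.~Cheeger, B.~Kleiner, and A.~Naor. Compression bounds for Lipschitz maps from the Heisenberg group to $L_1$. \emph{Acta Math.} 207, 2011.
\bibitem{Ch} M.~Christ. Near equality in the Riesz--Sobolev inequality. \emph{Acta Math. Sin. (Engl. Ser.)} 35, 2019.
\bibitem{FJ2} A.~Figalli and D.~Jerison. How to recognize convexity of a set from its marginals. \emph{J. Funct. Anal.} 266, 2014.
\bibitem{FJ1} A.~Figalli and D.~Jerison. Quantitative stability for sumsets in $\R^n$. \emph{J. Eur. Math. Soc.} 17, 2015.
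\bibitem{FMP} A.~Figalli, F.~Maggi, and A.~Pratelli. A mass transportation approach to quantitative isoperimetric inequalities. \emph{Invent. Math.} 182, 2010.
\bibitem{GK} D.~Gioev and I.~Klich. Entanglement entropy of fermions in any dimension and the Widom conjecture. \emph{Phys. Rev. Lett.} 96:100503, 2006.
\bibitem{HIM} K.~Hughes, A.~Israel, and A.~Mayeli. On the eigenvalue distribution of spatio-spectral limiting operators in higher dimensions, II. \emph{J. Fourier Anal. Appl.} 31:51, 2025.
\bibitem{KRD} S.~Karnik, J.~Romberg, and M.~A. Davenport. Improved bounds for the eigenvalues of prolate spheroidal wave functions and discrete prolate spheroidal sequences. \emph{Appl. Comput. Harmon. Anal.} 55, 2021.
\bibitem{KP} W.~Koppelman and J.~D. Pincus. Spectral representations for finite Hilbert transformations. \emph{Math. Z.} 71, 1959.
\bibitem{KL} A.~Kulikov and M.~Dam Larsen. Sharp estimates for eigenvalues of localization operators with applications to area laws. arXiv:2603.23832, 2026.
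\bibitem{LW} H.~J. Landau and H.~Widom. Eigenvalue distribution of time and frequency limiting. \emph{J. Math. Anal. Appl.} 77, 1980.
\bibitem{LSS} H.~Leschke, A.~V. Sobolev, and W.~Spitzer. Scaling of R\'enyi entanglement entropies of the free Fermi-gas ground state: a rigorous proof. \emph{Phys. Rev. Lett.} 112:160403, 2014.
\bibitem{MRS} F.~Marceca, J.~L. Romero, and M.~Speckbacher. Eigenvalue estimates for Fourier concentration operators on two domains. \emph{Arch. Ration. Mech. Anal.} 248, 2024.
\bibitem{NRT} F.~Nicola, F.~Riccardi, and P.~Tilli. On the existence of extremizers for the sum of eigenvalues of Toeplitz operators. arXiv:2607.20965, 2026.
\bibitem{Pe} C.~M. Petty. Isoperimetric problems. In \emph{Proceedings of the Conference on Convexity and Combinatorial Geometry}, Univ. Oklahoma, 1971.
\bibitem{Sch} R.~Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}. Second edition, Cambridge University Press, 2014.
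\bibitem{So1} A.~V. Sobolev. Pseudo-differential operators with discontinuous symbols: Widom's conjecture. \emph{Mem. Amer. Math. Soc.} 222, 2013.
\bibitem{So2} A.~V. Sobolev. On the Schatten--von Neumann properties of some pseudo-differential operators. \emph{J. Funct. Anal.} 266, 2014.
\bibitem{Ze} D.~Zelent. Stability of concentration in the Paley--Wiener space. arXiv:2610.01299, 2026.
\end{thebibliography}

\end{document}
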